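# Dar's conjecture up to a universal constant, and the Gaussian Rogers–Shephard inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dar conjectured in 1999 a sharp lower bound for the deficit in the Brunn–Minkowski inequality in terms of the volume of the intersection. We prove it in every dimension up to a universal constant factor. This gives a dimension-free stability theorem for the Brunn–Minkowski inequality with the optimal exponent, and an approximate correlation inequality inside an arbitrary convex body. We also prove that $\gamma(K)\gamma(L)\le\gamma(K\cap L)\gamma(K-L)$ for convex sets with Gaussian barycenter at the origin, answering a question of E. Milman, Nakamura and Tsuji.

## 1. Introduction

### Known results

For convex bodies $K,L\subset\mathbb R^n$ put $k=|K|^{1/n}$, $l=|L|^{1/n}$ and $m=\max_x|K\cap(L+x)|^{1/n}$. Dar [Da] conjectured that
$$|K+L|^{1/n}\ \ge\ m+\frac{kl}{m}\ =\ k+l+\frac{(k-m)(l-m)}{m}.\tag{1}$$
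Xi and Leng proved this in the plane [XL]; see also [Xi]. For $n\ge3$ only special cases are known [Da, Bö]. There are two kinds of general results in this direction.

First, Milman, Nakamura and Tsuji [MNT] proved that
$$\gamma(K)\gamma(L)\le\gamma(K\cap L)\gamma(K+L),\qquad |K||L|\le|K\cap L||K+L|\tag{2}$$
when the Gaussian, respectively Lebesgue, barycenters of $K,L$ are at the origin. Here $\gamma$ is the standard Gaussian measure. The second inequality gives $|K+L|^{1/n}\ge kl/m$. When $k=l$, this improves on Brunn–Minkowski only if $m<k/2$.

Second, suppose that $|K|=|L|=1$ and $|\frac{K+L}2|^{1/n}=1+\delta$. The stability estimates of Figalli–Maggi–Pratelli, Segal and Kolesnikov–Milman, surveyed in [Bö], have the form $m^n\ge1-Cn^\alpha\sqrt\delta$ with $\alpha>1$. Segal observed that (1) would give $\alpha=1$, which is optimal. Thus every estimate of this form is vacuous when $\delta\gg n^{-2}$. Eldan and Klartag [EK] obtained estimates that behave well in high dimension, but for transportation distance rather than for intersections.

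### New results

**Theorem 1.** *Let $K,L\subset\mathbb R^n$ be convex bodies with centroid at the origin and $k\le l$. Put $m=|K\cap L|^{1/n}$, $\kappa=10^{-3}$ and $m_*=m^\kappa k^{1-\kappa}$. Then*
$$|K+L|^{1/n}\ \ge\ m_*+\frac{kl}{m_*},\tag{3}$$
*and*
$$|K+L|^{1/n}\ \ge\ k+l+10^{-7}\,\frac{(k-m)(l-m)}{m}.\tag{4}$$

Both right-hand sides decrease in $m$. So (3) and (4) also hold for arbitrary convex bodies, with $m$ as in (1). In (3), the value $\kappa=0$ would be Brunn–Minkowski and $\kappa=1$ would give Dar's conjecture. We do not obtain the sharp constant. The remark ending Section 4 reduces it to the sharp constant in one quadratic inequality.

**Corollary 2.** *Let $K,L\subset\mathbb R^n$ be convex bodies with centroid at the origin.*

*(a) If $|K|=|L|=1$ and $|\frac{K+L}{2}|^{1/n}\le1+\delta$, then $|K\cap L|^{1/n}\ge e^{-1500\sqrt\delta}$.*

*(b) If $K,L$ lie in a convex body of volume $1$, and $|K|,|L|\ge e^{-\delta n}$ with $\delta\le1$, then $|K\cap L|\ge e^{-C\sqrt\delta\,n}$, where $C$ is universal.*

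The order $\sqrt\delta$ is optimal in both parts: take boxes with half of their sides of length $e^{s}$ and half of length $e^{-s}$, in opposite orders.

Our second theorem settles the problem posed after Theorem 1.3 of [MNT], where it is shown that Gaussian saturation cannot prove it.

**Theorem 3.** *If $K,L\subset\mathbb R^n$ are convex, with non-empty interior and Gaussian barycenter at the origin, then*
$$\gamma(K)\gamma(L)\le\gamma(K\cap L)\,\gamma(K-L).$$

### Method

In both proofs we take an extremal pair and translate $K$ and $L$ separately. This gives an inequality between four covariance matrices, which is essentially the information used by Gaussian saturation. We then add a trace inequality special to intersections.

For Theorem 1 this is a new dimension-free bound on a boundary matrix (Proposition 5). It produces a hyperplane whose sections contradict extremality in one dimension lower. For Theorem 3 the trace inequality comes from Royen's theorem.

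### Conventions and quoted facts

We write $A[v]=\langle Av,v\rangle$, and $\|A\|$ for the Hilbert–Schmidt norm. Boundary integrals are with respect to surface measure, and $\nu$ is the outer unit normal. Constants $c,C$ are universal unless they carry a subscript.

**(F1)** The following facts on isotropic log-concave measures are standard [BGVV].

- The support contains $cB_2^n$.
- The density is at most $C_ne^{-c_n|x|}$, and is at least $c_n$ at the origin.
- Under weak convergence, the densities converge pointwise off the boundary of the limiting support.
- Quadratic polynomials satisfy $\|q\|_{L^4}\le C\|q\|_{L^2}$.

**(F2)** (Letwin [Le, Theorem 1.2].) If $X$ is isotropic and log-concave and $W$ is symmetric, then $\operatorname{Var}W[X]\le8\|W\|^2$. Consequently $\|\mathbb E\langle X,v\rangle XX^{\mathsf T}\|^2\le8|v|^2$.

**(F3)** (Royen [Ro]; see the proof in [LM].) Let $f,g$ be even and log-concave, and let $X,X'$ be independent standard Gaussian vectors. Then $\mathbb Ef(X)g(tX+\sqrt{1-t^2}X')$ is non-decreasing in $t\in[0,1]$. For smooth $f,g$ with bounded derivatives, differentiating at $t=1$ gives $\int\langle\nabla f,\nabla g\rangle\,d\gamma\ge0$.

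## 2. Two boundary inequalities

The first inequality is obtained by the method of OpenAI's proof of the logarithmic Brunn–Minkowski inequality [OA]; for the centered setting see also [LSX]. The test fields and the estimate (5) come from [OA]. We include the computation because our measures are not even.

**Proposition 4.** *Let $\mu$ be a probability measure on a bounded open convex set $S$, with density $\rho=e^{-V_0}$, where $V_0$ is a convex polynomial of degree at most two. Let $a$ and $\Gamma$ be its barycenter and covariance. Then for all $v\in\mathbb R^n$,*
$$\int_{\partial S}\frac{\langle\nu,v\rangle^2}{\langle\nu,x-a\rangle}\,\rho\ \le\ \Gamma^{-1}[v].$$

*Proof.* **Moment coordinates.** First let $\mu=e^{-V}dx$ be a centered probability measure on $\mathbb R^n$, with $V$ smooth and uniformly convex. There is a smooth convex $\psi$ such that $x=\nabla\psi(z)$ is a diffeomorphism of $\mathbb R^n$ carrying $e^{-\psi}dz$ to $\mu$, and $\tau=\nabla^2\psi$ is positive definite and bounded. See [CK] for existence, [Kl, Fa] for the bound, and [CF] for regularity.

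Write $D_i=\partial/\partial x_i$ and $\partial_i=\partial/\partial z_i=\tau_{ik}D_k$, summing over repeated indices. The adjoint of $\partial_i$ in $L^2(\mu)$ is $\partial_i^*=x_i-\partial_i$. Put $\mathcal A=\partial_i^*D_i$. Differentiating $\log\det\tau=V(\nabla\psi)-\psi$ twice gives
$$\tau V''\tau=\tau-\mathcal A\tau-Q,\qquad Q_{ij}=\operatorname{tr}(\tau^{-1}\partial_i\tau\,\tau^{-1}\partial_j\tau).$$

Every distributional solution $g\in L^2(\mu)$ of $\mathcal A(\mathcal A-1)g=0$ is affine. This is proved in [OA, §5] by a cutoff argument that does not use parity. Hence the functions $u=\mathcal A(\mathcal A-1)f$, with $f\in C_c^\infty$, are dense in the orthogonal complement of the affine functions.

For such $f$ put $U=D^2f$, $P=\tau U$, $B=\tau U\tau$, and
$$W_a=\partial_i^*P_{ai}=\partial_a(\mathcal A-1)f.$$
Integration by parts gives, for every smooth $F$,
$$\mathbb E\,uF=\mathbb E\langle W,DF\rangle=\mathbb E\operatorname{tr}(BF''),\qquad \mathbb Eu^2=\mathbb EV''[W]+\mathbb E\operatorname{tr}(DW)^2 .$$

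**The tensor estimate.** We claim that
$$\mathbb E\operatorname{tr}(DW)^2\ \ge\ \mathbb E\operatorname{tr}(V''B\tau^{-1}B).\tag{5}$$
The matrix $DW-P$ is a symmetric matrix times $\tau^{-1}$, so it has real spectrum. Therefore $\operatorname{tr}(DW)^2\ge2\operatorname{tr}(DW\,P)-\operatorname{tr}P^2$. Using $D_j\partial_i^*=\partial_i^*D_j+\delta_{ij}-(D_j\tau_{ik})D_k$ and the formula for $\tau V''\tau$, we get
$$\mathbb E\operatorname{tr}(DW\,P)=\mathbb E\big[\operatorname{tr}P^2+D_jP_{ai}\,\partial_iP_{ja}-(D_j\tau_{ik})(D_kP_{ai})P_{ja}\big],$$
$$\mathbb E\operatorname{tr}(V''B\tau^{-1}B)=\mathbb E\big[\operatorname{tr}P^2-(D_k\tau_{ij})\,\partial_k(U\tau U)_{ij}-\operatorname{tr}(QU\tau U)\big].$$

The integrands are invariant under dual linear changes of $x$ and $z$. At a given point we may thus assume $\tau=I$ and $U=\operatorname{diag}(\lambda_i)$. The tensors $c_{ijk}=\partial_k\tau_{ij}$ and $t_{ijk}=D_kU_{ij}$ are fully symmetric, and $D_kP_{ai}=t_{aik}+\lambda_ic_{aik}$. Twice the first integrand, minus $\operatorname{tr}P^2$, minus the second integrand, equals
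$$\sum_{i,j,k}\big[2t_{ijk}^2+4\lambda_ic_{ijk}t_{ijk}+(\lambda_i^2+\lambda_i\lambda_j)c_{ijk}^2\big]=2\sum_{i,j,k}\Big(t_{ijk}+\frac{\lambda_i+\lambda_j}{2}c_{ijk}\Big)^2\ge0.$$
This proves (5).

**Translations.** Let $\{x:\langle\nu_j,x\rangle<b_j\ \forall j\}$ be a polytope, with one unit normal $\nu_j$ per facet. Up to a normalizing constant, take
$$V=V_0+\varepsilon|x|^2+\sum_{j\ge1}V_j,\qquad V_j=e^{q(\langle\nu_j,x\rangle-b_j)},$$
and move the origin to the barycenter of $e^{-V}$. Let $\Gamma$ be its covariance.

The function $h=\langle DV,v\rangle-\langle\Gamma^{-1}v,x\rangle$ is orthogonal to the affine functions. It satisfies $\mathbb Eh^2=\mathbb EV''[v]-\Gamma^{-1}[v]$ and $\mathbb E\,uh=\mathbb E\langle V''W,v\rangle$. So (5) gives
$$\mathbb EV''[v-W]+\mathbb E\operatorname{tr}(V''B\tau^{-1}B)\ \le\ \Gamma^{-1}[v]+\mathbb E(u-h)^2 .\tag{6}$$
For each $j\ge1$ we have
$$\mathbb E\langle DV_j,v\rangle=\mathbb E\langle DV_j,v-W\rangle+\mathbb E\operatorname{tr}(BV_j'').$$
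Also $DV_j\otimes DV_j=V_jV_j''$ and $\mathbb E\operatorname{tr}(\tau V_j'')=\mathbb E\langle x,DV_j\rangle$. By Cauchy–Schwarz,
$$\frac{(\mathbb E\langle DV_j,v\rangle)^2}{\mathbb EV_j+\mathbb E\langle x,DV_j\rangle}\ \le\ \mathbb EV_j''[v-W]+\mathbb E\operatorname{tr}(V_j''B\tau^{-1}B).$$
Sum over $j$, apply (6), and let $u\to h$. The sum of the left-hand sides is at most $\Gamma^{-1}[v]$.

As $q\to\infty$, the measure $qe^{qs}\exp(-e^{qs})\,ds$ is an approximate identity. Hence $DV_j\,d\mu$ converges to $\nu_j$ times the weighted surface measure of the $j$-th facet, and $\mathbb EV_j\to0$. Letting $\varepsilon\to0$ proves the proposition for polytopes. The general case follows from the weak continuity of support measures [Sc, §4.2]. ∎

**Proposition 5.** *Let $\mu$ be an isotropic probability measure on an open convex set $S$, whose density $\rho$ is log-affine on $S$. For every Borel set $\Omega\subset\partial S$, the matrix $\Pi=\int_\Omega\nu x^{\mathsf T}\rho$ satisfies*
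$$\|\Pi\|^2\le100\operatorname{tr}\Pi .$$

*Proof.* By truncating $S$ and renormalizing affinely, we may assume that $S$ is bounded. Run Eldan's stochastic localization [El]:
$$d\rho_t(x)=\rho_t(x)\,\langle\Gamma_t^{-1/2}(x-a_t),dB_t\rangle,\qquad\rho_0=\rho,$$
where $a_t,\Gamma_t$ are the barycenter and covariance of $\rho_t$. Each $\rho_t$ has the form required in Proposition 4.

Let $\Theta_j=\mathbb E[Y_jYY^{\mathsf T}]$, where $Y=\Gamma_t^{-1/2}(X-a_t)$ and $X\sim\rho_t$. By (F2), $\sum_j\Theta_j^2\le8I$. Itô's formula gives $da_t=\Gamma_t^{1/2}dB_t$ and
$$d\Gamma=\Gamma^{1/2}\Big(\sum_j\Theta_jdB^j-I\,dt\Big)\Gamma^{1/2},\qquad d\Gamma^{-1}=\Gamma^{-1/2}\Big(-\sum_j\Theta_jdB^j+\Big(I+\sum_j\Theta_j^2\Big)dt\Big)\Gamma^{-1/2}.$$

Fix a matrix $R$, and put $R_t=\Gamma_t^{-1/2}R\,\Gamma_t^{1/2}$ and $w_t=\Gamma_t^{-1/2}Ra_t$. The drift of $\|R_t\|^2$ is
$$\sum_j\big(\|\Theta_jR_t\|^2-\langle\Theta_jR_t,R_t\Theta_j\rangle\big)\le16\|R_t\|^2 .$$
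The drift of $|w_t|^2$ is
$$|w_t|^2+\sum_j|\Theta_jw_t-R_te_j|^2\le17|w_t|^2+2\|R_t\|^2 .$$
Since $w_0=0$, stopping and Gronwall's lemma give
$$\mathbb E|w_t|^2\le2te^{17t}\|R\|^2 .\tag{7}$$
They also bound $\mathbb E(|w_\sigma|^2+\|R_\sigma\|^2)$ uniformly over stopping times $\sigma\le1$.

Put $\zeta_t=\int_\Omega\nu\rho_t$ and $\Pi_t=\int_\Omega\nu(x-a_t)^{\mathsf T}\rho_t$. The drift of $\rho_t(x)a_t$ is $\rho_t(x)(x-a_t)$. Therefore $e^t\Pi_t$ is a local martingale. So is
$$M_t=\langle\zeta_t,Ra_t\rangle+(1-e^{t-s})\langle\Pi_t,R\rangle,\qquad 0\le t\le s:=\tfrac1{17}.$$

To see that $M$ is a true martingale, note that an isotropic density $\tilde\rho$ of the present type satisfies $\int_\partial(1+|x|)\tilde\rho\le C_n$. Indeed, apply the divergence theorem to $(1+|x|)x\tilde\rho$, and use $\langle\nu,x\rangle\ge c$ and $\langle x,\nabla\log\tilde\rho\rangle\le\log(\tilde\rho(x)/\tilde\rho(0))\le C_n$. Passing to the isotropic coordinates of $\rho_t$ gives $|M_t|\le C_n(|w_t|+\|R_t\|)$, which yields uniform integrability.

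Since $\operatorname{tr}\Pi_t\ge0$, we have $\mathbb E\operatorname{tr}\Pi_s\le e^{-s}\operatorname{tr}\Pi$. Proposition 4 and Cauchy–Schwarz give $\langle\zeta_s,Ra_s\rangle^2\le|w_s|^2\operatorname{tr}\Pi_s$. Together with (7),
$$(1-e^{-s})^2\langle\Pi,R\rangle^2=(\mathbb EM_s)^2\le e^{-s}\operatorname{tr}\Pi\cdot2se^{17s}\|R\|^2 .$$
Take $R=\Pi$ and use $(1-e^{-s})^2\ge s^2e^{-s}$. We obtain $\|\Pi\|^2\le34e\operatorname{tr}\Pi\le100\operatorname{tr}\Pi$. ∎

## 3. Three lemmas

For an open convex set $T\ni0$, define
$$\Lambda_T(\theta)=\log\int_Te^{\langle\theta,x\rangle}dx,\qquad\phi(T)=\inf_\theta\Lambda_T(\theta).$$
The functional $\phi$ is monotone and additive on products, and $\phi(AT)=\phi(T)+\log|\det A|$. Also $\phi(T)\le\log|T|$, with equality if $T$ is bounded with centroid $0$.

If $T$ contains a line, then $\phi(T)=\infty$. Otherwise we call $T$ *admissible*. In that case $\Lambda_T$ is coercive and has an open domain, so it has a minimizer $\theta_T$. The function $\rho_T=e^{\langle\theta_T,x\rangle-\phi(T)}\mathbf 1_T$ is then a centered probability density with entropy $\phi(T)$. Let $\Sigma_T$ be its covariance. We have
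$$\phi(T-v)=\phi(T)-\langle\theta_T,v\rangle-\tfrac12\Sigma_T^{-1}[v]+o(|v|^2),\tag{8}$$
$$\phi(T)\le\tfrac12\log\det(2\pi e\Sigma_T),\qquad T\supset c\,\Sigma_T^{1/2}B_2^n .\tag{9}$$

For $u\ne0$ define $\Delta(T,u)$ by
$$\phi(T\cap u^\perp)=\phi(T)-\tfrac12\log\big(2\pi\Sigma_T[u]/|u|^2\big)+\Delta(T,u),$$
where the left side is computed in $u^\perp$. The quantity $\Delta$ is unchanged if one linear map is applied to both $T$ and $u^\perp$.

**Lemma 6.** *(i) $|\Delta(T,u)|\le C$.*

*(ii) Let $T_n\subset\mathbb R^n$ be admissible, with $M^{-1}I\le\Sigma_{T_n}\le MI$. Let $u_n$ be a centered Gaussian vector whose covariance satisfies $\operatorname{tr}W_n=1$ and $W_n\le(M/n)I$. If $M$ is fixed, then $\Delta(T_n,u_n)\to0$ in probability as $n\to\infty$.*

Part (ii) is in the spirit of Hall and Li's theorem on random projections [HL].

*Proof.* After a linear change of variables, rescaling $u$ and changing $M$, we may assume that $X\sim\rho_T$ is isotropic. We have
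$$\phi(T\cap u^\perp)-\phi(T)=\min_{w\perp u}\log\int_{u^\perp}e^{\langle w,x\rangle}\rho_T .\tag{10}$$

(i) Let $|u|=1$, and let $f$ be the density of $\xi=\langle X,u\rangle$. Taking $w=0$ bounds (10) above by $\log f(0)\le C$. For the minimizing $w$, the function $g(t)=\log\int_{tu+u^\perp}e^{\langle w,x\rangle}\rho_T$ is concave by Prékopa's theorem. Two applications of Jensen's inequality give
$$g(0)\ge\mathbb Eg(\xi)\ge\mathbb E\log f(\xi)+\mathbb E\langle w,X\rangle\ge-\tfrac12\log2\pi e .$$

(ii) Put $\Phi(t)=\mathbb E_X[Xe^{it\langle u,X\rangle}]$. Let $X'$ be an independent copy of $X$, and let $q=W[X-X']$. By (F1) and (F2), $\|q-2\|_{L^4}=O(n^{-1/2})$. Also
$$\mathbb E\langle X,X'\rangle=0,\qquad \mathbb E\langle X,X'\rangle q=-2,\qquad\mathbb E\langle X,X'\rangle^2=n.$$
Taylor expansion at $q=2$ therefore gives, for fixed $t$,
$$\mathbb E_u|\Phi(t)|^2=\mathbb E\langle X,X'\rangle e^{-t^2q/2}=t^2e^{-t^2}+O(n^{-1/2}).$$
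Moreover $\mathbb E_u\langle\Phi(t),u\rangle=it\,\mathbb E\,W[X]e^{-t^2W[X]/2}\to ite^{-t^2/2}$, and $\mathbb E|u|^2=1$. Since $|\Phi|\le1$, dominated convergence shows that, in probability,
$$\int|\Phi(t)-ite^{-t^2/2}u|^2e^{-t^2}dt\to0,\qquad |u|\to1.\tag{11}$$

It suffices to show that $\Delta\to0$ along any deterministic sequence satisfying (11). Let $w_n\perp u_n$ be a unit vector whose span contains the minimizer in (10). Let $f_n$ be the density of $(\langle X,u_n\rangle/|u_n|,\langle X,w_n\rangle)$. Along a subsequence these vectors converge in law to an isotropic log-concave vector $(\xi,\eta)$ with density $f$.

By (11), $\mathbb E\xi e^{it\xi}=ite^{-t^2/2}$ and $\mathbb E\eta e^{it\xi}=0$. So $\xi$ is standard normal and $\mathbb E[\eta\mid\xi]=0$. In particular the line $\{0\}\times\mathbb R$ meets the interior of the support of $f$. By continuity,
$$\int f(0,y)\,dy=(2\pi)^{-1/2},\qquad\int yf(0,y)\,dy=0.$$
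By (F1), the convex functions $s\mapsto\int e^{sy}f_n(0,y)\,dy$ converge near $s=0$ to the corresponding function for $f$. That function has a strict minimum at $0$. Hence their minima tend to $(2\pi)^{-1/2}$, and $\Delta\to0$. ∎

The next lemma uses the regularized determinant familiar from the theory of Brown measures.

**Lemma 7.** *For $0<\varepsilon<1$ put $\beta=\varepsilon^6/16$. If $Z$ is an $n\times n$ matrix with $\|Z\|^2\le(1-\varepsilon)n$, then there is $z\in\mathbb C$ with $|z|\le1$ such that at least $\beta n$ singular values of $Z-z$ are at most $\varepsilon$.*

*Proof.* Suppose not. Put $r=\varepsilon^5/4$, $Y=Z-z$, and $h(z)=\frac1n\log\det(Y^*Y+r)$. By the AM–GM inequality, $h(0)\le r-\varepsilon\le-3\varepsilon/4$. By Jensen's formula for $\det(z-Z)$, the mean of $h$ on the unit circle is non-negative.

On the other hand, if $s_j$ are the singular values of $Y$, then for $|z|\le1$,
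$$\partial\bar\partial h=\frac rn\operatorname{tr}\big[(Y^*Y+r)^{-1}(YY^*+r)^{-1}\big]\le\frac rn\sum_j(s_j^2+r)^{-2}\le\frac\beta r+\frac r{\varepsilon^4}=\frac\varepsilon2 .$$
So $h-\frac\varepsilon2|z|^2$ is superharmonic in the disc, and the mean is at most $h(0)+\varepsilon/2<0$. This is a contradiction. ∎

From now until the end of Section 4, fix $0<\lambda<\frac12$ and put
$$d=\kappa(1-2\lambda),\quad c_1=\lambda+d,\quad c_2=1-\lambda,\quad H=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda).$$
Note that $c_1+c_2=1+d$, $c_1<\frac12<c_2-d$, and $H\le\log2$. For $s=(s_K,s_L,s_N,s_S)\in(0,\infty)^4$, let
$$G(s)=\log s_N+d\log s_S-c_1\log s_K-c_2\log s_L .$$

**Lemma 8.** *Suppose that $0\le p\le100$, and that for all $v_1,v_2\in\mathbb R$,*
$$\frac{(v_1+v_2)^2}{s_N^2}+d\,\frac{(v_1+p(v_2-v_1))^2}{s_S^2}\le c_1\frac{v_1^2}{s_K^2}+c_2\frac{v_2^2}{s_L^2}.$$
*Then $G(s)\ge H$.*

*Proof.* By homogeneity assume $s_K=1$, and write $s_L=r$. The hypothesis extends to complex $v_i$, with squared moduli. Take $v_1=1$ and $v_2=z$ with $|z|=r$. The inequality $\log y\le y-1$ gives
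$$G(s)\ge\log|1+z|+d\log|1+p(z-1)|-c_2\log r .$$

*Case $r\ge1$.* Take $z=r$. Then $G(s)\ge\log(1+r)-(1-\lambda)\log r\ge H$.

*Case $r\le\frac14$.* Take $z=ir$. Since $|1-p+ipr|\ge r/\sqrt{1+r^2}$, we get $G(s)\ge(c_2-d)\log\frac1r\ge\log2$.

*Case $\frac14<r<1$.* Choose $z$ with $|1+z|^2=4r$, which is possible because $(1-r)^2\le4r\le(1+r)^2$. Then $|z-1|^2=2(1-r)^2$. With $x=p(1-r)$,
$$|1+p(z-1)|^2=1-(3-r)x+2x^2\ge\max\big(1-3x,\tfrac7{128}\big)\ge e^{-10x}.$$
For the last step, consider $x\le0.3$ and $x\ge0.3$ separately. Since $x\le100\log\frac1r$,
$$G(s)\ge\log2+\big(\tfrac12-\lambda-500d\big)\log\tfrac1r=\log2 .\qquad∎$$

## 4. Proof of Theorem 1

For admissible $K,L\subset\mathbb R^n$ write $N=K+L$ and $S=K\cap L$, and put
$$F(K,L)=\phi(N)+d\,\phi(S)-c_1\phi(K)-c_2\phi(L),\qquad F_n=\inf F .$$
The functional $F$ is $GL_n$-invariant. We prove that
$$F_n\ge nH\quad\text{for all }n.\tag{12}$$

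**Step 1: the infimum is attained.** Normalize so that $\Sigma_K=I$ and $\Sigma_L=\operatorname{diag}(r_i^2)$. By (9),
$$F\ge\sum_i\big[\log\max(1,r_i)+d\log\min(1,r_i)-c_2\log r_i\big]-C_n\ge\lambda\sum_i|\log r_i|-C_n .$$
Along a minimizing sequence $(K_j,L_j)$, the $r_i$ therefore stay in a compact subset of $(0,\infty)$.

By (F1), the sets contain a fixed ball, the densities have a common exponential majorant, and $\theta_{K_j},\theta_{L_j},\phi(K_j),\phi(L_j)$ are bounded. Pass to a subsequence along which these quantities converge and, by Blaschke selection, the sets converge locally to open convex sets $K,L$. By dominated convergence the limiting densities are centered probability densities. So $K,L$ are admissible, $\phi(K_j)\to\phi(K)$ and $\phi(L_j)\to\phi(L)$.

Every compact subset of $N$ eventually lies in $N_j$. The vectors $\theta_{N_j}$ are bounded, since $N_j$ contains a fixed ball and $\phi(N_j)$ is bounded above. Fatou's lemma gives $\phi(N)\le\liminf\phi(N_j)$, and likewise for $S$. Thus $(K,L)$ is a minimizer, and $N$ is admissible.

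**Step 2: choice of dimension.** Suppose that (12) fails. Taking products shows that $F_n$ is subadditive. Hence there is $\eta>0$ such that
$$F_n-F_{n-1}\le H-\eta$$
for infinitely many $n$. Consider only such $n$, and let $(K,L)$ be a minimizer in $\mathbb R^n$.

Put $\sigma_T(u)=\Sigma_T[u]^{1/2}$ for $T\in\{K,L,N,S\}$. The sum of $K\cap u^\perp$ and $L\cap u^\perp$ lies in $N\cap u^\perp$, and their intersection is $S\cap u^\perp$. So $F_{n-1}\le F(K\cap u^\perp,L\cap u^\perp)$ gives
$$G(\sigma(u))\le H-\eta+\sum_T|\Delta(T,u)|\qquad\text{for all }u\ne0.\tag{13}$$

**Step 3: translations.** Let $\Omega=\partial S\cap\partial L$, and define
$$\Pi=\int_\Omega\nu x^{\mathsf T}\rho_S,\qquad\zeta(\theta)=e^{-\Lambda_S(\theta)}\int_\Omega\nu\,e^{\langle\theta,x\rangle},$$
where $\rho_S$ is extended continuously to $\overline S$. Since $\rho_S$ is centered, $\zeta(\theta_S+w)=\zeta(\theta_S)+\Pi w+o(|w|)$.

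For small $e$ put $S_e=K\cap(L-e)\subset2S$. For $\theta$ near $\theta_S$ we claim that
$$\Lambda_{S_e}(\theta)\le\Lambda_S(\theta)-\langle\zeta(\theta),e\rangle .\tag{14}$$
The function $t\mapsto\Lambda_{S_{te}}(\theta)$ is concave by Prékopa's theorem, so it suffices to bound its right derivative at $0$. Integrate along lines parallel to $e$, and let $x$ be an endpoint of a chord of $S$. If $x\in\Omega$, the corresponding endpoint for $S_{te}$ is no further out than $x-te$. Otherwise $x\in\partial K$, and that endpoint is no further out than $x$. Dominated convergence bounds the derivative by $-\langle\zeta(\theta),e\rangle$, proving (14).

Let $v_1,v_2$ be small, and put $e=v_2-v_1$. Then $(K-v_1)\cap(L-v_2)=S_e-v_1$. Apply (14) with $\theta=\theta_S+\Sigma_S^{-1}(v_1+\Pi^{\mathsf T}e)$ to get
$$\phi(S_e-v_1)\le\phi(S)-\langle\theta_S,v_1\rangle-\langle\zeta(\theta_S),e\rangle-\tfrac12\Sigma_S^{-1}[v_1+\Pi^{\mathsf T}e]+o(|v_1|^2+|v_2|^2).$$
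Combine this with (8) and $F(K-v_1,L-v_2)\ge F(K,L)$. The linear terms must cancel, and the quadratic terms give, for all $v_1,v_2$,
$$\Sigma_N^{-1}[v_1+v_2]+d\,\Sigma_S^{-1}[v_1+\Pi^{\mathsf T}(v_2-v_1)]\le c_1\Sigma_K^{-1}[v_1]+c_2\Sigma_L^{-1}[v_2].\tag{15}$$
The adjoint of a contraction is a contraction. So for all $u,w$,
$$c_1^{-1}\Sigma_K[u+w-\Pi w]+c_2^{-1}\Sigma_L[u+\Pi w]\le\Sigma_N[u]+d^{-1}\Sigma_S[w].\tag{16}$$

**Step 4: the four covariances are comparable.** Taking $w=0$ in (16) and $v_1=v_2$ in (15) gives
$$\Sigma_N\ge\Sigma_K,\qquad\Sigma_N\ge\Sigma_L,\qquad\Sigma_S\ge d\,(\Sigma_K^{-1}+\Sigma_L^{-1})^{-1}.$$
By (13) and Lemma 6(i), $G(\sigma(u))\le C$ for every $u$.

Choose coordinates in which $\Sigma_K,\Sigma_L$ are diagonal. For a coordinate vector $u$, the bounds above give $\lambda|\log(\sigma_K(u)/\sigma_L(u))|\le C_\lambda$. Thus $\Sigma_K$ and $\Sigma_L$ are comparable, and $\Sigma_N,\Sigma_S\ge c_\lambda\Sigma_K$. The bound $G(\sigma(u))\le C$, now used for all $u$, gives $\Sigma_N,\Sigma_S\le C_\lambda\Sigma_K$.

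From now on use coordinates with $\Sigma_S=I$. Then $C_\lambda^{-1}I\le\Sigma_T\le C_\lambda I$ for all four sets, uniformly in $n$.

**Step 5: a good hyperplane.** Proposition 5 says that $\|\Pi/50-I\|^2\le n$. Fix $0<\varepsilon<\frac12$ and apply Lemma 7 to $\sqrt{1-\varepsilon}\,(\Pi/50-I)$. We obtain $z\in\mathbb C$ with $|z-50|\le50$, and a subspace $E\subset\mathbb C^n$ with $\dim E\ge\beta n$, such that
$$|\Pi\xi-z\xi|\le C\varepsilon|\xi|\qquad\text{for all }\xi\in E.$$
Let $P_E$ be the orthogonal projection onto $E$. Put
$$p=\operatorname{Re}z\in[0,100],\qquad W=\frac{P_E+\overline{P_E}}{2\dim E},\qquad s_T^2=\operatorname{tr}(\Sigma_TW).$$
Then $W$ is real symmetric, $\operatorname{tr}W=1$, and $0\le W\le(\beta n)^{-1}I$.

Let $u$ be a centered Gaussian vector with covariance $W$. As $n\to\infty$, we have $\sigma_T(u)/s_T\to1$ in probability by Chebyshev's inequality. Also $\Delta(T,u)\to0$ in probability by Lemma 6(ii). Therefore (13) gives
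$$G(s)\le H-\eta+o(1).\tag{17}$$

Inequality (16) extends to complex vectors. Apply it to $(a\xi,b\xi)$ with $a,b\in\mathbb R$, and average over an orthonormal basis $\xi$ of $E$. Discarding the non-negative contribution of $\operatorname{Im}z$, we get
$$\frac{s_K^2}{c_1}(a+b-pb)^2+\frac{s_L^2}{c_2}(a+pb)^2\le s_N^2a^2+\frac{s_S^2}{d}b^2+C_\lambda\varepsilon(a^2+b^2).\tag{18}$$

The parameters $(s,p)$ lie in a compact subset of $(0,\infty)^4\times[0,100]$ that is independent of $n$ and $\varepsilon$. Let $n\to\infty$ and then $\varepsilon\to0$, along subsequences. The limit of (18) is the dual form of the hypothesis of Lemma 8. Hence $G(s)\ge H$ in the limit, contradicting (17). This proves (12).

**Step 6: conclusion.** Apply (12) to the interiors of the bodies in Theorem 1. Since $\phi\le\log|\cdot|$, with equality for $K$ and $L$,
$$|K+L|^{1/n}\ge e^Hk^\lambda l^{1-\lambda}(k/m)^{\kappa(1-2\lambda)}=\Big(\frac{m_*}{\lambda}\Big)^{\lambda}\Big(\frac{kl/m_*}{1-\lambda}\Big)^{1-\lambda}.$$
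This holds for $0<\lambda<\frac12$, and for $\lambda=\frac12$ by continuity. Taking $\lambda=m_*/(m_*+kl/m_*)\le\frac12$ proves (3).

For (4), first suppose $m\ge k/4$, so that $m_*\le4m$. From $m_*\le(1-\kappa)k+\kappa m$ we get $k-m_*\ge\kappa(k-m)$ and $l-m_*\ge\kappa(l-m)$. By (3),
$$|K+L|^{1/n}-k-l\ge\frac{(k-m_*)(l-m_*)}{m_*}\ge\frac{\kappa^2}{4}\cdot\frac{(k-m)(l-m)}{m}.$$
If instead $m<k/4$, then $k+l\le kl/(2m)$. Now (2) gives $|K+L|^{1/n}-k-l\ge kl/(2m)$, which implies (4). ∎

*Proof of Corollary 2.* With $k=l=1$, inequality (3) gives $1+\delta\ge\cosh(\kappa\log m)$. Hence $\log(1/m)\le\sqrt{2\delta}/\kappa$, which proves (a). For (b), shrink both bodies about the origin to volume $e^{-\delta n}$. Their average has volume at most $1$, so after rescaling (a) applies with $e^\delta-1\le2\delta$ in place of $\delta$. ∎

**Remark.** If Proposition 5 holds with $1$ in place of $100$, the same proof gives Dar's conjecture exactly. In that case $p\in[0,1]$, and Lemma 8 holds with $d=1-2\lambda$ by taking $z=r$ for every $r$. We do not know whether this sharp form of Proposition 5 is true.

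## 5. Proof of Theorem 3

**Lemma 9.** *Let $A_1,A_2\ge0$ be $n\times n$ matrices. Put $\Sigma_i=(I+A_i)^{-1}$ for $i=1,2$, $\Sigma_0=(I+A_1+A_2)^{-1}$, and $\Sigma_*=\Sigma_1+\Sigma_2-\Sigma_0$. Then*
$$\operatorname{tr}\Sigma_*^{-1}\ge n+\operatorname{tr}(A_1\Sigma_0A_2).$$

*Proof.* By continuity assume $A_2>0$. Put $M=I+A_2$ and $P=M+A_1$. Then $(\Sigma_1-\Sigma_0)^{-1}=PA_2^{-1}P-P$, so
$$\Sigma_*^{-1}=M-M\big(PA_2^{-1}P-P+M\big)^{-1}M .$$
We have $A_2^{-1}=M^{-1}+(MA_2)^{-1}$ and $PM^{-1}P+M\ge2P$. Therefore
$$\big(PA_2^{-1}P-P+M\big)^{-1}\le\big(P+P(MA_2)^{-1}P\big)^{-1}=P^{-1}-(M^2+A_1)^{-1}.$$
Since $M^2\ge M$,
$$\operatorname{tr}M^2(M^2+A_1)^{-1}=n-\operatorname{tr}A_1(M^2+A_1)^{-1}\ge n-\operatorname{tr}A_1P^{-1}=\operatorname{tr}MP^{-1}.$$
Combining these,
$$\operatorname{tr}\Sigma_*^{-1}\ge\operatorname{tr}M-\operatorname{tr}(A_2MP^{-1})=n+\operatorname{tr}(A_2A_1P^{-1}).\qquad∎$$

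In this section, for any open convex set $T\ni0$, redefine
$$\phi(T)=\min_\theta\log\int_Te^{\langle\theta,x\rangle}d\gamma=\min_\theta\big[\tfrac12|\theta|^2+\log\gamma(T-\theta)\big].$$
Then $\phi(T)\le\log\gamma(T)$, with equality when the Gaussian barycenter of $T$ is $0$. Let $\theta_T$ be the minimizer. Let $\rho_T$ be the Lebesgue density of the centered probability measure proportional to $\mathbf 1_Te^{\langle\theta_T,x\rangle}\gamma$, and let $\Sigma_T$ be its covariance.

The Brascamp–Lieb variance inequality gives $A_T:=\Sigma_T^{-1}-I\ge0$. Direct differentiation gives
$$\nabla_v^2\,\phi(T-v)\big|_{v=0}=-A_T,\qquad\frac{d}{dt}\phi(e^{tR}T)\Big|_{t=0}=\operatorname{tr}R(I-\Sigma_T).\tag{19}$$
Also $\operatorname{tr}(I-\Sigma_T)=\int_{\partial T}\langle\nu,x\rangle\rho_T$. So $A_T=0$ only if $T=\mathbb R^n$.

Write $N=K-L$ and $S=K\cap L$. Fix $\varepsilon>0$ and put
$$F(K,L)=\phi(N)+\phi(S)-(1+\varepsilon)\big(\phi(K)+\phi(L)\big).$$
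We show that $F$ is minimized at $K=L=\mathbb R^n$, where it vanishes. Letting $\varepsilon\to0$ then proves the theorem.

**Existence of a minimizer.** The relative entropy of $\rho_T$ with respect to $\gamma$ is $-\phi(T)$. Hence $\phi(T)\le\frac12\log\det\Sigma_T+\frac n2$. Apply the first inequality in (2) to the ellipsoids $c\Sigma_K^{1/2}B_2^n\subset K$ and $c\Sigma_L^{1/2}B_2^n\subset L$. This gives
$$F\ge-\varepsilon(\phi(K)+\phi(L))-C_n .$$
Along a minimizing sequence, $\Sigma_K$ and $\Sigma_L$ are therefore bounded below, and the sets contain a fixed ball. Blaschke selection produces a minimizer $(K,L)$, as in Step 1.

**Linear maps.** Applying $e^{tR}$ to both sets and using (19) gives
$$2I-\Sigma_N-\Sigma_S=(1+\varepsilon)(2I-\Sigma_K-\Sigma_L).$$
Use the notation of Lemma 9 with $A_1=(1+\varepsilon)A_K$ and $A_2=(1+\varepsilon)A_L$. Then $I-\Sigma_1\le(1+\varepsilon)(I-\Sigma_K)$, with equality only if $A_K=0$, and similarly for $L$. Hence
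$$E_2:=\Sigma_1+\Sigma_2-\Sigma_N-\Sigma_S\ge0,$$
and $E_2=0$ only if $K=L=\mathbb R^n$. It remains to prove that $\operatorname{tr}E_2\le0$.

**Translations.** Let $\Psi(x_1,x_2)=\log\gamma((K-x_1)\cap(L-x_2))$. For small $y_1,y_2$ put $w=\Sigma_0(A_1y_1+A_2y_2)$ and $v_i=y_i-w$. The definition of $\phi$ and minimality give
$$\Psi(\theta_S+y_1,\theta_S+y_2)\ge F(K,L)-\tfrac12|\theta_S+w|^2+(1+\varepsilon)\big(\phi(K-v_1)+\phi(L-v_2)\big)-\phi(N-v_1+v_2),\tag{20}$$
with equality at $y=0$. The right-hand side is smooth. By (19), its Hessian at $0$ is $-\mathcal Q$, where
$$\mathcal Q[y]=A_1[y_1]+A_2[y_2]-\Sigma_0[A_1y_1+A_2y_2]-A_N[y_1-y_2].$$
The restriction of $\mathcal Q$ to the diagonal $y_1=y_2$ is $I-\Sigma_0$. Its off-diagonal block is $\mathcal Q_{12}=A_N-A_1\Sigma_0A_2$.

**The trace inequality.** Let $f,g$ be positive, bounded, smooth log-concave functions with bounded derivatives. For each $z$, the function $f_z(y)=f(\frac{z+y}{\sqrt2})f(\frac{z-y}{\sqrt2})$ is even and log-concave, and so is $g_z$. Let $\mu$ be the probability measure proportional to $fg\,\gamma$. By (F3),
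$$\Big(\int fg\,d\gamma\Big)^2\operatorname{tr}\operatorname{Cov}_\mu(\nabla\log f,\nabla\log g)=\iint\langle\nabla f_z,\nabla g_z\rangle\,d\gamma(y)\,d\gamma(z)\ge0.\tag{21}$$

Let $f^\delta,g^\delta$ be the convolutions of $\mathbf 1_K,\mathbf 1_L$ with a Gaussian of covariance $\delta I$. Put
$$\Psi_\delta(x_1,x_2)=\log\int f^\delta(x+x_1)\,g^\delta(x+x_2)\,d\gamma(x).$$
This function is concave, and $\Psi_\delta\to\Psi$ uniformly near $(\theta_S,\theta_S)$. The off-diagonal block of $-\nabla^2\Psi_\delta$ has non-positive trace, by (21). The restriction of $-\nabla^2\Psi_\delta$ to the diagonal is $I$ minus the covariance of the normalized integrand.

Subtract $|y|^4$ from the right side of (20), so that the contact at $0$ is strict. The difference between $\Psi_\delta$ and this function has local minima at points tending to $y=0$. At those points, $0\le-\nabla^2\Psi_\delta\le\mathcal Q+o(1)$. A subsequential limit $\mathcal H$ of these matrices satisfies
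$$\mathcal H\le\mathcal Q,\qquad\operatorname{tr}\mathcal H_{12}\le0,\qquad\mathcal H|_{\rm diagonal}=I-\Sigma_S .$$

**Conclusion.** The restriction of $\mathcal Q-\mathcal H\ge0$ to the diagonal is $E_1:=\Sigma_S-\Sigma_0\ge0$. Its restriction to the antidiagonal is also non-negative, so $4\operatorname{tr}(\mathcal Q-\mathcal H)_{12}\le\operatorname{tr}E_1$. Therefore
$$\operatorname{tr}\Sigma_N^{-1}-n-\operatorname{tr}(A_1\Sigma_0A_2)=\operatorname{tr}\mathcal Q_{12}\le\tfrac14\operatorname{tr}E_1 .$$

On the other hand, $\Sigma_N=\Sigma_*-E_1-E_2$ and $0<\Sigma_*\le2I$. Convexity of $X\mapsto\operatorname{tr}X^{-1}$ and Lemma 9 give
$$\operatorname{tr}\Sigma_N^{-1}\ge\operatorname{tr}\Sigma_*^{-1}+\operatorname{tr}\Sigma_*^{-2}(E_1+E_2)\ge n+\operatorname{tr}(A_1\Sigma_0A_2)+\tfrac14\operatorname{tr}(E_1+E_2).$$
Comparing the last two displays yields $\operatorname{tr}E_2\le0$. ∎
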